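\documentclass{amsproc}
\usepackage{amssymb}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\proj}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\V}{\mathbb V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\hM}{\widehat{\mathcal M}}
\newcommand{\Mss}{\mathcal M^{\mathrm{ss}}}
\newcommand{\oM}{\overline M}
\newcommand{\g}{\mathfrak g}
\newcommand{\m}{\mathfrak m}
\newcommand{\RG}{\mathbf R\Gamma}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Bun}{Bun}
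\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}

\begin{document}
\title[Theta functions for $G$-bundles on the plane]
{Theta functions for $G$-bundles on the plane.\\
A strange duality via blow-up}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $G$ be a simple and simply connected complex algebraic group. In this paper we describe the {\it theta functions}, that is, the sections of powers of the determinant line bundle, on moduli spaces of $G$-bundles on $\proj^2$. The answer is given in terms of conformal blocks on plane curves. The proof compares bundles on the plane with bundles on its blowup.

On a curve, theta functions are conformal blocks \cite{BL,Fa2,KNR}. On a surface they were proposed as four-dimensional conformal blocks in \cite{LMNS}, and the associated Euler characteristics are the $K$-theoretic Donaldson invariants \cite{GNY}. For $G=\SL_r$, Le Potier's strange duality conjecture predicts what they are on $\proj^2$. Let $\bP$ be the space of plane curves of degree $d$. Theta functions of degree $d$ on bundles with $c_2=n$ should be dual to sections of $\cF(n)$ on $\bP$, where $\cF$ is the direct image of the $r$th power of the theta bundle on a moduli space of one-dimensional sheaves. Cases of small degree, and the case $n=r$, are proved in \cite{Da,Abe,Yu}.

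A general group has no such dual moduli space. However the fiber of $\cF$ at a smooth curve is dual to the space of level one conformal blocks for $\SL_r$ \cite{BNR}, and this makes sense for any $G$. We construct a coherent sheaf $\V$ on $\bP$ whose fiber at an arbitrary curve is dual to the level one theta functions of that curve. Our main result is an isomorphism
\begin{equation*}
   H^0(\Mss_n,L^d)\;\cong\;H^0(\bP,\V(n))^*
\end{equation*}
for {\it every\/} $G$, {\it every\/} $d\ge1$, and {\it every\/} $n$ for which stable $G$-bundles exist. Here $\Mss_n$ is the stack of semistable $G$-bundles on $\proj^2$ with $c_2=n$. Thus one sheaf, defined in terms of curves only, contains the theta functions for all these instanton numbers.

Let us describe the role of the blowup. Nakajima and Yoshioka \cite{NY1,NY3} connect the moduli spaces of sheaves on a surface and on its blowup by a chain of wall-crossings. The first wall produces the divisor of bundles which are nontrivial on the exceptional curve. Their quiver is not available for general $G$, but this divisor is, and its general point is an elementary transform of a bundle with smaller $c_2$. Restriction to it gives an operator $\partial_x$ which lowers $n$ by one, for each center $x\in\proj^2$. These operators make the duals of the spaces of theta functions into a graded module over the coordinate ring of $\bP$.

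We then prove two things. First, the variation of $x$ yields a differential equation, analogous to the Ward identity in conformal field theory, which identifies the sheaf of this module with $\V$. This gives the duality for large $n$, with no control on the bound. Second, we show that the compactified moduli spaces on the blowups at one and two points have log terminal singularities. A vanishing theorem on them lets us descend from large $n$ to the least possible one. The control of singularities comes from the Poisson structure \cite{Bo}. It is suggested by the theory of symplectic singularities \cite{Be} and by the volume forms of \cite{AMW}.

Two questions are left open. We say nothing about the finitely many $n\ge0$ for which no stable bundle exists. We also do not compute $\V$ at singular curves when $d\ge3$. In particular, for $\SL_r$ we do not compare it with Le Potier's sheaf there.

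\subsection*{Notations}

Let $\g$ be the Lie algebra of $G$, $\theta$ the highest root, and $h$ the dual Coxeter number. A bundle means a principal $G$-bundle, and $\Bun(\cdot)$ is the stack of bundles. We normalize $c_2$ by $c_2(\ad E)=2h\,c_2(E)$.

Stability is slope stability. A bundle $E$ is semistable (resp.\ polystable) if and only if $\ad E$ is so. It is stable if and only if it is polystable and $H^0(\ad E)=0$, and then all its associated vector bundles are polystable \cite{RS,AB}. Let $n_G$ be the least second Chern class of a stable bundle on $\proj^2$. Such bundles exist by \cite{Ba}.

The letter $X$ denotes the blowup of $\proj^2$ at $k\ge0$ distinct points, with exceptional curves $C_1,\dots,C_k$ and canonical class $K$. A {\it line\/} in $X$ is a line missing these points. Its class is $\ell$, and we put $f_i=\ell-C_i$.

\section{Conformal blocks on plane curves -- Main result}\label{sec:main}

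\subsection{Preliminary}

Fix $d\ge1$. Let $V=H^0(\proj^2,\cO(d))$, and let $\bP$ be the space of lines in $V$. Let $\cB\to\bP$ be the stack of pairs $(\Gamma,\cP)$ of a curve $\Gamma\in\bP$, possibly non-reduced, and a bundle $\cP$ on it. It is smooth over $\bP$. Its fibers are irreducible by Lemma~\ref{lem:extend}, whose proof is independent of the rest of the paper.

For a smooth curve $\Gamma$, the Picard group of $\Bun(\Gamma)$ is infinite cyclic. The $2h$th power of its positive generator is $\det\RG(\ad\cP)^{-1}$, and the generators fit together in families \cite{LS,Fa3}. Since $\cB$ is smooth with irreducible fibers, they extend to a unique line bundle $\lambda$ on $\cB$ which is trivial along the section given by the trivial bundle. By the same uniqueness,
\begin{equation}\label{eq:det}
  \lambda^{2h}\cong\det\RG(\ad\cP)^{-1}\otimes\det\RG(\g\otimes\cO_\Gamma).
\end{equation}
For smooth $\Gamma$, the space $H^0(\Bun(\Gamma),\lambda)$ is that of level one conformal blocks, and is nonzero by the Verlinde formula. For $\Gamma=\proj^1$ it is spanned by a section $\vartheta$, which is $1$ at the trivial bundle and cuts out the reduced divisor of nontrivial bundles.

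Let $\rho(E,\Gamma)=(\Gamma,E|_\Gamma)$, where $E$ is a bundle on $\proj^2$ with $c_2=n$. By \eqref{eq:det}, the degree of $\rho^*\lambda^{2h}$ along $\bP$ is $\chi(\g\otimes\cO(-d))-\chi(\ad E(-d))=2hn$. Hence $\rho^*\lambda=L_d\boxtimes\cO(n)$ for a line bundle $L_d$. We put $L=L_1$.

If $\Gamma$ is a union of $d$ general lines, $\Bun(\Gamma)$ is a bundle over $\Bun(\proj^1)^d$ whose fiber is a power of $G$. Its Picard group is therefore $\mathbb Z^d$, and \eqref{eq:det} gives $L_d\cong L^d$. Thus
\begin{equation}\label{eq:rho}
   \rho^*\lambda=L^d\boxtimes\cO(n).
\end{equation}

\subsection{The statement}

\begin{Theorem}\label{thm:main}
\textup{(1)} There are a coherent sheaf $\V$ on $\bP$ and a section $\mathbf u\in H^0(\cB,\lambda\otimes\V)$ which induces a bijection
\[
   \Hom(\V,\cF)\longrightarrow H^0(\cB,\lambda\otimes\cF)
\]
for every coherent sheaf $\cF$ on $\bP$.

\textup{(2)} For every $n\ge n_G$, the section $\rho^*\mathbf u$ induces an isomorphism
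\[
   H^0(\bP,\V(n))^*\longrightarrow H^0(\Mss_n,L^d).
\]

\textup{(3)} For $n>n_G$ this space is $H^0(\oM,L^d)$, where $\oM$ is the normal compactification defined in \S\ref{subsec:deg}, and $H^i(\oM,L^d)=0$ for $i>0$.
\end{Theorem}

Property (1) determines $\V$, and shows that its fiber at any $\Gamma$ is dual to $H^0(\Bun(\Gamma),\lambda)$. By (3), the $K$-theoretic Donaldson invariant $\chi(\oM,L^d)$ equals $\dim H^0(\bP,\V(n))$.

\subsection{Lines and conics}

\begin{Corollary}
For $d=1,2$, any $G$ and any $n\ge n_G$, we have $H^0(\Mss_n,L^d)\cong S^nV$. The dimensions are $\binom{n+2}2$ and $\binom{n+5}5$ respectively.
\end{Corollary}

\begin{proof}
We have $H^1(\cO_\Gamma)=0$ for all $\Gamma\in\bP$, so the trivial bundle is open and dense in $\Bun(\Gamma)$. Hence the homomorphism $\cO\to\V$ given by the value of $\mathbf u$ at the trivial bundle is surjective. As $\V$ has generic rank one, it is an isomorphism.
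\end{proof}

\section{Elementary transforms on blowup}\label{sec:blowup}

\subsection{Moduli stacks}\label{subsec:stacks}

Bundles on $\proj^1$ correspond to double cosets of the Weyl group in the affine Weyl group. The codimension of a bundle in $\Bun(\proj^1)$ is the length of the shortest representative. A nontrivial shortest representative begins and ends with the affine reflection, so its length is not $2$. Thus the trivial bundle is open, the bundle of type $\theta^\vee$ has codimension one, and all others have codimension at least three.

We shall often combine this with the following remark.
\begin{equation}\label{eq:smooth}
\parbox{.84\textwidth}{If $R=\bigcup R_i\subset X$ is a nodal union of smooth rational curves, the restriction $\Bun(X)\to\prod\Bun(R_i)$ is smooth at every $E$ with $H^0(\ad E(K+R))=0$.}
\end{equation}

Let $\cM(X,n)$ be the stack of bundles on $X$ with $c_2=n$ which are trivial on some line. There \eqref{eq:smooth} applies whenever $R\cdot\ell\le2$. So $\cM(X,n)$ is smooth of dimension $2hn-\dim G$, and the bundles trivial on a fixed line and on all $C_i$ are dense. These come from $\proj^2$. The framed moduli space on $\proj^2$ is connected \cite{BFG}, hence $\cM(X,n)$ is irreducible.

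We write $\cM_n=\cM(\proj^2,n)$. It is open in $\Mss_n$. Its complement has codimension at least two, by \eqref{eq:smooth} for a pair of lines. Therefore
\[
  \Theta_n:=H^0(\cM_n,L^d)=H^0(\Mss_n,L^d).
\]
On $\cM(X,n)$ we also define $L$ by restriction to a line. Let $D_i$ be the divisor of bundles nontrivial on $C_i$, and $D_i^\circ$ its open part where the type is $\theta^\vee$.

Let $C$ be one of the exceptional curves, lying over $x$. The coroot $\theta^\vee$ grades $\g=\bigoplus_{|j|\le2}\g_j$ with $\dim\g_{\pm2}=1$. The bundle $\cO(C)^{\theta^\vee}$ has adjoint bundle $\bigoplus\g_j\otimes\cO(jC)$, whose twist by $\cO_C(i)$ has no $H^1$ for $i\ge1$. So any $\widehat E$ of type $\theta^\vee$ on $C$ is isomorphic to it on the formal neighborhood of $C$.

After contracting $C$, the bundle $\widehat E$ extends across $x$ to a bundle $E$ with $c_2(E)=c_2(\widehat E)-1$. We call $\widehat E$ an {\it elementary transform\/} of $E$. The elementary transforms of $E$ at $x$ form the variety $G(\widehat\cO_x)/I$, where $I$ is the automorphism group of the local model:
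\[
  \operatorname{Lie}I=(\g_{\ge0}\otimes\widehat\cO_x)\oplus(\g_{-1}\otimes\m_x)\oplus(\g_{-2}\otimes\m_x^2).
\]
This variety is an affine bundle with fiber $\g_{-2}\otimes\m_x/\m_x^2$ over the closed orbit $G\cdot[\g_2]\subset\proj(\ad E_x)$. Thus $D_i^\circ$ is a fiber bundle over the moduli stack with $c_2=n-1$ on the contracted surface. In particular $D_i$ is irreducible.

\begin{Lemma}\label{lem:general}
\textup{(1)} For $n\ge n_G$, a general member of $\cM_n$ is stable.

\textup{(2)} Let $U$ be a nontrivial irreducible representation and $e\in\mathbb Z$. For large $n$, a general $E\in\cM_n$ satisfies $H^0(U(E)(e))=0$.
\end{Lemma}

\begin{proof}
(1) A stable $E$ stays stable on a smooth curve $\Gamma$ of high degree, by the restriction theorem for the summands of $\ad E$ \cite[Ch.~7]{HL}. Take an elementary transform at $x\notin\Gamma$ and deform it out of $D$. The result is stable on $\Gamma$, hence stable.

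(2) The sections of $U(\widehat E)(e\ell)$ are sections of $U(E)(e)$, and their values at $x$ have no component of negative weight. A given nonzero section violates this for a general elementary transform. By semicontinuity, the generic value of $h^0$ decreases with $n$ until it is zero.
\end{proof}

\subsection{Moving the center}

Let $\hM\to\proj^2$ be the stack of pairs $(x,\widehat E)$, where $\widehat E\in\cM(X,n+1)$ for the blowup $X$ at $x$, and $\widehat E|_C$ is trivial or of type $\theta^\vee$. It is the union of $\cM_{n+1}\times\proj^2$ and a smooth divisor $D^\circ$.

For $E\in\cM_n$ let $Y_E\subset\proj(\ad E)$ be the bundle of closed orbits over $\proj^2$. Let $Y$ be the union of the $Y_E$ and $q\colon D^\circ\to Y$ the affine bundle above. The spaces
\[
 W_x=\Ext^1(\m_x,\ad E)\subset H^1(\proj^2\setminus x,\ad E)
\]
form a vector bundle $W$ on $\proj^2$, with an exact sequence
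\begin{equation}\label{eq:W}
  0\to H^1(\ad E)\otimes\cO\to W\to\ad E\otimes K^{-1}\to0.
\end{equation}
Let $W'$ be the preimage of $\cO(-1)\otimes K^{-1}$ in the pull-back of $W$ to $Y_E$. A tangent vector to $\hM$ at a point of $D^\circ$ deforms $E$ on $\proj^2\setminus x$, so it has a class in $H^1(\proj^2\setminus x,\ad E)$.

\begin{Lemma}\label{lem:local}
\textup{(1)} This class lies in $W'$. It identifies the normal bundle of $D^\circ$ with $q^*(\cO(-1)\otimes K^{-1})$. For stable $E$ it identifies the normal bundle of $q^{-1}(Y_E)$ with $q^*W'$.

\textup{(2)} Let $S\to\hM$ be a small smooth analytic chart at a point of $D^\circ$, and $S_0$ the preimage of $D^\circ$. The chart extends to a neighborhood of $S_0\times\C^2$ in $S\times\C^2$ so that each $\{s\}\times\C^2$ with $s\in S_0$ maps isomorphically onto a fiber of $q$, while the induced family of bundles on $\proj^2$, punctured at the center over $S_0$, is pulled back from $S$.
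\end{Lemma}

\begin{proof}
Take affine coordinates $u=(u_1,u_2)$ centered at $x$. Outside the origin of the $(u,t)$-space we have the $\SL_2$-bundle
\[
  \cQ=\Coker\bigl({}^t(u_1,u_2,t)\colon\cO\to\cO^{\oplus3}\bigr).
\]
For $b\in\C^2$ we blow up $u=tb$ and write $u-tb=\epsilon\cdot(z,w)$, where $\epsilon$ is the canonical section of $\cO(C)$. Put
\[
  \widehat\cQ^b=\Coker\bigl({}^t(z,w,t)\colon\cO(C)\to\cO^{\oplus2}\oplus\cO(C)\bigr).
\]
(Compare the two descriptions of the bundle $\cQ$ in \cite[\S3]{NY1}.) This is locally free, and equals $\cO(-C)\oplus\cO(C)$ at $t=0$. The substitution $(v_1,v_2,v_3)\mapsto(v_1+b_1v_3,v_2+b_2v_3,v_3)$ identifies it with the pull-back of $\cQ$ away from $C\cap\{t=0\}$.

We induce these bundles to $G$ through the root subgroup $\SL_2$ of $\theta$. The $H^1$ of $\bigoplus\g_j\otimes\cO(jC)$ near $C$ is one-dimensional, and $\widehat\cQ^0$ is a versal family. By Artin approximation, the family over $S$ is induced from $\widehat\cQ^0$ near $C$, for a local equation $t$ of $S_0$. (A dependence of $t$ on $u$ is removed by an automorphism of $\cO^{\oplus2}\oplus\cO(C)$.)

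On $\{u\ne0\}$ the bundle $\cQ$ is an extension of $\cO$ by $\cO$, whose class is $t$ times the Koszul class. Hence the local class of $\partial/\partial t$ spans $\g_2\otimes\Ext^2(\C_x,\cO)$. A vector tangent to $D^\circ$ gives the corresponding deformation of $E$ on the whole plane. This proves (1).

For (2) we replace $\widehat\cQ^0$ by $\widehat\cQ^b$. At $t=0$ this changes the elementary transform by the element $u_2b_1-u_1b_2$ of $\g_{-2}\otimes\m_x/\m_x^2$.
\end{proof}

\subsection{Boundary values}

The line bundle $\rho^*\lambda$ is defined on $\hM\times\bP$ except where the bundle is in $D^\circ$ and $x\in\Gamma$. This locus has codimension two, so $\rho^*\lambda$ extends as $\widehat L\boxtimes\cO(n+1)$. On $D^\circ\times\bP$ it agrees with $L^d\boxtimes\cO(n)$ outside the divisor $\{x\in\Gamma\}$. Comparing degrees along $\bP$, we see that the two differ by exactly this divisor. Thus
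\[
   \widehat L|_{D^\circ}=L^d\boxtimes\cO_{\proj^2}(d).
\]

An element $\varphi\in\Theta_{n+1}$ is a rational section of $\widehat L$. Suppose it has order $j\in\mathbb Z$ along $D^\circ$. In Lemma~\ref{lem:local}(2), trivialize $\widehat L$ using a curve which avoids the center. Then $\varphi$ does not depend on $b$. Therefore its leading term is pulled back by $q$, and gives for each $E$ an element of
\begin{equation}\label{eq:leading}
   H^0\bigl(Y_E,\cO(j)\otimes K^{j}\otimes\cO_{\proj^2}(d)\bigr).
\end{equation}
This space is zero for $j<0$. So $\varphi$ is regular on $\hM$, and restriction to $D^\circ$ defines
\[
   \partial\colon\Theta_{n+1}\to\Theta_n\otimes V.
\]

We regard a point $x\in\proj^2$, with a chosen lift to $\C^3$, as an element of $V^*=H^0(\bP,\cO(1))$. These elements span $V^*$. Let $\partial_x\colon\Theta_{n+1}\to\Theta_n$ be the contraction of $\partial$ with $x$. For $x\ne y$, an element of $\Theta_{n+2}$ is regular on the moduli stack of the blowup at $x$ and $y$. Its restriction to $D_1^\circ\cap D_2^\circ$ can be computed in two orders, so $\partial_x\partial_y=\partial_y\partial_x$.

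Let $\cF$ be coherent on $\bP$ and $\sigma\in H^0(\cB,\lambda\otimes\cF)$. By \eqref{eq:rho} its pull-back to $\cM_n\times\bP$ is an element $\sigma_n\in\Theta_n\otimes H^0(\cF(n))$. We have
\begin{equation}\label{eq:eigen}
   \partial_x\sigma_{n+1}=x\cdot\sigma_n .
\end{equation}
Indeed both sides, as sections over $\proj^2\times\bP$, agree by construction outside $\{x\in\Gamma\}$, and this divisor is flat over $\bP$.

\section{Compactified moduli spaces}\label{sec:cpt}

In \S\S\ref{subsec:num}--\ref{subsec:sing} we assume $n>n_G$ and $k\le2$.

\subsection{A numerical inequality}\label{subsec:num}

\begin{Lemma}\label{lem:num}
Let $G'\subset G$ correspond to a proper connected subdiagram of the Dynkin diagram. Let $h'$ be its dual Coxeter number and $\iota$ its Dynkin index. Then
\[
   c:=2n(h-h'/\iota)-\dim G+\dim G'\ge3.
\]
\end{Lemma}

\begin{proof}
As $c$ increases with $n$, we need lower bounds for $n$. There is a stable bundle $E$ on $\proj^2$ with $c_2=n-1$.

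For classical $G$, the vector bundle associated with $E$ and the standard representation is polystable of degree zero. Since $\operatorname{Aut}E$ is finite, it has no trivial summand for $\SL_r$ and $\Sp_{2r}$, and at most one for $\Spin_r$. The Riemann--Roch formula gives $n\ge r+1$, $n\ge2r+1$ and $2n\ge r+1$ respectively. Hence $c$ is at least
\[
\begin{array}{ll}
 (r-s)(r-s+2) & \text{for }\SL_s\subset\SL_r,\\
 (r-s)(2r-2s+1) & \text{for }\Sp_{2s}\subset\Sp_{2r},\\
 (2r+1)(r+2-s)+s^2-1 & \text{for }\SL_s\subset\Sp_{2r},\ s\le r,\\
 (r-s)(r-s+3)/2 & \text{for }\Spin_s\subset\Spin_r,\ s\le r-2,\\
 (r+1)(r-2-s)-\binom r2+s^2-1 & \text{for }\SL_s\subset\Spin_r,\ 2s\le r,\ r\ge7.
\end{array}
\]
Each is at least $3$.

For exceptional $G$ we use the map $E\mapsto[\vartheta_{n-1}(E)]$ to the curve of jumping lines. By \eqref{eq:eigen}, the closure of its image contains all unions of $n-1$ lines. Hence $2h(n-1)-\dim G\ge2(n-1)$. For $G_2,F_4,E_6,E_7,E_8$ we get $n\ge4,5,5,5,6$. For these values, the minimum of $c$ over the subdiagrams is $5,9,7,5,29$, attained at $A_1,B_3,D_5,E_6,E_7$.
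\end{proof}

\subsection{Degenerations}\label{subsec:deg}

We adapt the construction of Le Potier and Li (see \cite[\S8.2]{HL}, and \cite{Ba} for principal bundles). Put
\[
   A=a\ell-b\textstyle\sum C_i,\qquad a=d+3h,\quad b=h+1.
\]
Then $a>2b$, so $A$ is ample. The walls for the vector bundles $\ad E$ with $c_2(E)\le n$ are locally finite \cite[\S4.C]{HL}. We choose ample classes $H_0=A,H_1,\dots,H_k$ forming a rational basis of $\operatorname{Pic}X$, such that no wall meets the interior of their cone. Stability now refers to $H=\sum H_j$. A semistable bundle is then semistable for every $H_j$. Let $\Mss$ be the stack of semistable bundles on $X$ with $c_2=n$. It is smooth, as $K\cdot A<0$.

\begin{Lemma}\label{lem:compare}
\textup{(1)} The complements of $\Mss\cap\cM(X,n)$ in $\Mss$ and in $\cM(X,n)$ have codimension at least two. The same holds for smaller $c_2$.

\textup{(2)} If $k\ge1$, the members of $\Mss\setminus\cM(X,n)$ which are nontrivial on $C_k$ have codimension at least three.

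\textup{(3)} A general member of $\Mss$ is stable.
\end{Lemma}

\begin{proof}
(1) On $\Mss$ we apply \eqref{eq:smooth} to two lines, using $(K+2\ell)\cdot A=-a+kb<0$. The nef cone is spanned by $\ell$ and the $f_i$. So an unstable member of $\cM(X,n)$ is nontrivial on all smooth curves of some class $f_i$, and we apply \eqref{eq:smooth} to two of them.

(2) For $k=1$ we use $C_1$ and two lines. For $k=2$, note that a bundle trivial on $C_1$ and on a smooth curve of class $f_1$ is trivial on nearby lines. So it suffices to use $C_1,C_2$ and a line, or else $C_2$ and two curves of class $f_1$. In these three cases $(K+R)\cdot A$ is $-a+2b$, $-2a+4b$ and $-a+b$, which are negative.

(3) A general member is the pull-back of a stable bundle on $\proj^2$, and is semistable for all ample classes. For a reduction to a maximal parabolic subgroup of $H$-degree zero, the degree would then be zero for all classes, including $\ell$. This is impossible.
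\end{proof}

For a sheaf $F$ of rank zero on $X$, the line bundle $\det\RG(\ad E\otimes F)^{-1}$ depends only on $\xi=c_1(F)$, since $\det\ad E$ is trivial. We denote it by $\delta(\xi)$ and extend $\delta$ additively. Then
\begin{equation}\label{eq:delta}
  \delta(\ell)=L^{2h},\qquad\delta(C_i)=\cO(2hD_i),\qquad\delta(K)=K_{\Mss}^2.
\end{equation}
The last isomorphism comes from Serre duality and the triangle
\[
 \RG(\ad E\otimes K)\to\RG(\ad E)\to\RG(\ad E|_\Sigma)
\]
for an anticanonical curve $\Sigma$. If $F$ is pure of dimension one with $\chi(F)=0$, then $\delta(c_1(F))$ has a canonical section $\sigma_F$, which vanishes where $H^0(\ad E\otimes F)\ne0$.

A {\it degeneration\/} consists of a smooth variety $T$, a smooth divisor $T_0$, and a bundle on $(X\times T)\setminus Z$, where $Z\subset X\times T_0$ is finite over $T_0$. For $t\in T_0$ the bundle extends to a bundle $E_t$ on $X$. We shrink $T$ so that the reflexive extension $\cA$ of the adjoint bundle is flat over $T$ with torsion free fibers. Then $\cA$ extends $\delta(\xi)$ and $\sigma_F$ to $T$.

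Let $l_x$ be the length of $\ad E_t/\cA_t$ at $x$. It is the degree of the map $S^3\to\SL(\g)$ which compares trivializations of $E_t$ and of a nearby member on a ball around $x$. This map factors through $G$, so $l_x$ is divisible by $2h$. If all $l_x$ vanish, the bundle extends over $Z$ by purity. By multiplicativity of determinants,
\begin{equation}\label{eq:value}
   \sigma_F(t)=\sigma_F(E_t)\prod_x u_F(x)^{l_x}
\end{equation}
up to a nonzero factor common to all $F$ of one class. Here $u_F$ is a fixed equation of the Fitting support of $F$.

We use the semistable reduction theorem \cite{Ba,GS}: a semistable bundle over the fraction field of a discrete valuation ring extends, after a finite extension, outside finitely many points of the special fiber, with semistable restriction to that fiber.

For each of $H_0,\dots,H_k,H$ we choose finitely many sheaves $F$ of a common class with $\chi(F)=0$. They are vector bundles on smooth curves in a large multiple of the polarization. By boundedness, the restriction theorem and Faltings' criterion \cite{Fa1}, we can arrange the following:
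\begin{itemize}
\item For every semistable $E$ with $c_2\le n$ and every set of at most $n$ points, each collection contains an $F$ which avoids the points and has $\sigma_F(E)\ne0$.
\item For one smooth curve $\Gamma_0\in|mH|$, $m\gg0$, the $\sigma_F$ with $F$ on $\Gamma_0$ have no common zero on the moduli space of semistable bundles on $\Gamma_0$.
\end{itemize}
If $k\ge1$, we add to the collection for $H$ a sheaf $F_0$ of the same class which is a sum of sheaves $\cO_R(-1)$. Here $R$ runs over smooth curves of classes $\ell$, $f_i$, $C_k$, and $C_k$ does occur.

These sections define a morphism $\sigma$ from $\Mss$ to a product of projective spaces. By \eqref{eq:value}, they still have no common zero on a degeneration with semistable $E_t$.

Let $M^{\mathrm s}$ be the coarse moduli space of stable bundles \cite{GS}. For $m\gg0$, restriction to $\Gamma_0$ is unramified on the stable locus and preserves stability. The determinant bundle is ample on the moduli space of $\Gamma_0$. So $\sigma$ is quasi-finite on $M^{\mathrm s}$. We define $\oM$ as the normalization of the closure of the image of $\sigma$ in $\C(M^{\mathrm s})$. It contains $M^{\mathrm s}$ as an open subset, and receives a morphism from $\Mss$.

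Since the $H_j$ form a basis, every $\delta(\xi)$ descends to a $\Q$-line bundle on $\oM$. Its pull-back to a semistable degeneration is the one defined by $\cA$. The class $\delta(H)$ is ample and $\delta(A)$ is nef. The latter is also big, since $A-\varepsilon H$ is a positive combination of $\ell$ and the $f_i$, and $\delta(\ell)$, $\delta(f_i)$ are effective.

\subsection{The boundary}

Let $M^\circ\subset M^{\mathrm s}$ consist of the members of $\cM(X,n)$ which, if $k\ge1$, are trivial or of type $\theta^\vee$ on $C_k$. Let $\overline D_i\subset\oM$ be the closure of the image of $D_i$.

\begin{Proposition}\label{prop:boundary}
The complement of $M^\circ$ has codimension at least two in $\oM$. Its intersection with $\overline D_k$ has codimension at least three in $\oM$.
\end{Proposition}

\begin{proof}
Inside $M^{\mathrm s}$ this follows from Lemma~\ref{lem:compare} and \S\ref{subsec:stacks}. A point of $\oM\setminus M^{\mathrm s}$ is the limit of a semistable degeneration in which either some $l_x$ is positive or $E_t$ is not stable. In the latter case we degenerate $E_t$ further to its Jordan--H\"older graded bundle, without changing $\sigma$. As $\sigma$ is finite on $\oM$, it suffices to bound two subsets of its image.

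The first comes from degenerations with some $l_x>0$. By \eqref{eq:value} its points have coordinates
\[
 \sigma_F(E)\prod_{i=1}^ju_F(x_i)^{2h},\qquad c_2(E)=n-j,\quad j\ge1.
\]
For fixed $j$ they form an irreducible set. For general $E$ and $x_j$, an arc through an elementary transform of $E$ at $x_j$ is a degeneration with limit $E$ and $l_{x_j}=2h$. So the set for $j$ lies in the closure of that for $j-1$. The set for $j=1$ has dimension at most
\[
 2h(n-1)-\dim G+2=\dim\oM-(2h-2),
\]
because a general bundle with $c_2=n-1$ has finitely many automorphisms. The coordinate $\sigma_{F_0}$ is nonzero at its general point and vanishes on $\overline D_k$. This gives both bounds.

The second subset comes from polystable bundles with $c_2=n$ which are not stable. Such a bundle is induced from a stable bundle for a proper Levi subgroup. The line bundles attached to its characters have degree zero for every $H_j$, so they are trivial. Thus it is induced from stable bundles for the simple factors $G_i'$ of the derived group, with second Chern classes $n_i\ge0$ and $\sum\iota_in_i=n$. They depend on $\sum(2h_i'n_i-\dim G_i')$ parameters. Lemma~\ref{lem:num}, for the factor with the largest $h_i'/\iota_i$, shows that the codimension is at least three.
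\end{proof}

\subsection{Singularities}\label{subsec:sing}

Let $\Delta\ge0$ be the branch divisor of the stack of stable bundles over $M^{\mathrm s}$, with its usual coefficients $1-1/e$. By \eqref{eq:delta} and Proposition~\ref{prop:boundary}, we have $2(K_{\oM}+\Delta)\sim_\Q\delta(K)$.

\begin{Proposition}\label{prop:klt}
The pair $(\oM,\Delta)$ is Kawamata log terminal.
\end{Proposition}

\begin{proof}
Take a prime divisor over $\oM$, with log discrepancy $\alpha$. By semistable reduction, it is dominated by the divisor $T_0$ of a semistable degeneration for which $T\to\oM$ is generically finite. Let $e$ be the ramification index. A local generator of $\delta(K)$ on $T$ gives a rational bicanonical form of order $2(e\alpha-1)$ along $T_0$. It is enough to show that this form is regular.

We work over the local ring $R$ of $T$ at the generic point of $T_0$. Let $\cT$ be the tangent module of $T$, and $j$ the inclusion of the complement of $Z$ in $X_R$. Let $\cE$ be the homotopy fiber product of
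\[
  \mathbf R\mathcal Hom(\cA,\cA)\longrightarrow\mathbf Rj_*\mathcal End(\ad E)\longleftarrow\mathbf Rj_*\ad E .
\]
It coincides with $\ad E$ outside $Z$. The Kodaira--Spencer classes of $\cA$ and of $E$ agree in the middle term, so they lift to $\cE$. Using also Serre duality for $\cA$, we get morphisms over $R$
\[
   \cT[-1]\to\RG(\cE),\qquad \RG(\cE\otimes K)\to\cT^\vee[-1].
\]
Both are isomorphisms over the fraction field, because $T$ is generically \'etale over the stable locus and the Killing form is nondegenerate.

Choose a smooth anticanonical curve $\Sigma$ disjoint from $Z$. We represent $Q=\RG(\ad E|_\Sigma)$ by a complex $Q^0\to Q^1$ of finite free $R$-modules, so that $\det Q=\delta(K)$. The triangle $\RG(\cE\otimes K)\to\RG(\cE)\to Q$ gives
\[
   \operatorname{Cone}(\cT[-1]\to Q)\longrightarrow\RG(\cE\otimes K)[1]\longrightarrow\cT^\vee .
\]
The cone of the composite is represented by a square matrix
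\[
   Q^0\oplus\cT\longrightarrow Q^1\oplus\cT^\vee
\]
with entries in $R$. Its determinant is a homomorphism $\det Q\to(\det\cT^\vee)^2$. Over the fraction field it is the isomorphism of \eqref{eq:delta}, up to a constant. So the form is regular.
\end{proof}

The automorphism groups act trivially on $L$ over $\cM(X,n)$, since $L$ is generated by the sections $\vartheta$ of lines. A general point of $D_i$ is a general elementary transform of a stable bundle. It is stable, by restriction to a curve, and has only central automorphisms. Hence the automorphism groups act trivially on $\cO(D_i)$ in codimension one.

So $L$ and $D_i$ define integral $\Q$-Cartier Weil divisors on $\oM$, whose reflexive sheaves restrict on $M^\circ$ to the direct images from the stack. Put $B=dL-\sum\overline D_i$. Then
\[
  2h\,(B-K_{\oM}-\Delta)\sim_\Q\delta(A)
\]
is nef and big. The Kawamata--Viehweg theorem \cite[Th.~2.70]{KM} gives
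\begin{equation}\label{eq:KV}
   H^i(\oM,\cO(B))=0\qquad(i>0).
\end{equation}

For any integral combination of $L$ and the $D_i$, the sections on $\oM$ and on $\cM(X,n)$ are the same. In one direction we use Proposition~\ref{prop:boundary}. In the other, a power of a section on $\oM$ pulls back to a regular section on $\Mss$, and we use Lemma~\ref{lem:compare}(1). The case $k=0$ proves Theorem~\ref{thm:main}(3), and shows that $\Theta_n$ is finite dimensional for $n>n_G$.

\subsection{Extension of theta functions}

\begin{Proposition}\label{prop:ext}
Let $n\ge n_G$, and let $x\ne y$ be points of $\proj^2$.

\textup{(1)} $\partial_x\colon\Theta_{n+1}\to\Theta_n$ is surjective.

\textup{(2)} If $\varphi\in\Theta_{n+1}$ and $\partial_x\varphi=0$, there is $\psi\in\Theta_{n+2}$ with $\partial_y\psi=\varphi$ and $\partial_x\psi=0$.
\end{Proposition}

\begin{proof}
For (1) we blow up $x$. For (2) we blow up $x$ and then $y$. We take $\oM$ with $c_2=n+k$ and consider
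\[
   0\to\cO(B)\to\cO(B+\overline D_k)\to\mathcal R\to0 .
\]
By Proposition~\ref{prop:klt} and \cite[Cor.~5.25]{KM}, the first two sheaves are Cohen--Macaulay. So $\mathcal R$ is a Cohen--Macaulay sheaf on $\overline D_k$.

The given element is a section of $L^d$ on $\cM_n$ in case (1), and a section of $L^d(-D_1)$ on the moduli stack of the blowup at $x$ in case (2). Pulling it back to $D_k^\circ$, we get a section of $\mathcal R$ over $M^\circ$. It extends to $\overline D_k$ by Proposition~\ref{prop:boundary}. By \eqref{eq:KV} it lifts to a section of $\cO(B+\overline D_k)$, which is the required theta function.
\end{proof}

In particular, the space of sections of $L^d(-D_1)$ on the blowup with $c_2=n+1$ has dimension $\dim\Theta_{n+1}-\dim\Theta_n$. For Euler characteristics in rank two, this is a blowup formula of \cite{GY}.

\section{Inverse construction}\label{sec:inverse}

We recover the sheaf $\V$ from the spaces $\Theta_n$.

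\subsection{Finite generation}

The transposes of the commuting operators $\partial_x$ make
\[
   N=\bigoplus_{n>n_G}N_n,\qquad N_n=\Theta_n^*,
\]
a graded module over the coordinate ring of $\bP$.

\begin{Lemma}
The module $N$ is finitely generated.
\end{Lemma}

\begin{proof}
We must show that $\partial$ is injective for large $n$. A nonzero element of its kernel has a leading term \eqref{eq:leading} with $j\ge1$. This is a section of $U_j(E)(d-3j)$, where $U_j$ has highest weight $j\theta$. For $3j>d$ there is no such section, because $E$ is trivial on a general line. For the finitely many other $j$, we apply Lemma~\ref{lem:general}(2).
\end{proof}

We define $\V$ as the coherent sheaf associated with $N$. The identity of $\Theta_n$ gives a section $\mathbf u_n$ of $L^d\boxtimes\V(n)=\rho^*(\lambda\otimes\V)$ on $\cM_n\times\bP$. By definition
\begin{equation}\label{eq:un}
  \partial_x\mathbf u_{n+1}=x\cdot\mathbf u_n .
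\end{equation}
We shall prove that these sections descend to $\cB$.

\subsection{A Ward identity}

Let $\cM_n'\subset\cM_n$ be defined by $H^2(\ad E(-d))=0$. Then $\rho\colon\cM_n'\times\bP\to\cB$ is smooth. Its relative tangent space at $(E,[s])$ is $H^1(\ad E(-d))\otimes\C s$.

The bundle $\rho^*\lambda$ has a canonical connection along the fibers of $\rho$, and hence so does $L^d$. For a section $\varphi$ of $L^d$ we obtain a derivative
\[
   \nabla_s\varphi(E)\in L^d_E\otimes H^1(\ad E\otimes K(d)).
\]
It is linear in $s\in V$, being a section of $\cO_{\bP}(1)$. If $\varphi(E)=0$, it is the product of $s$ and the differential $d\varphi\in L^d_E\otimes H^1(\ad E\otimes K)$.

\begin{Proposition}\label{prop:ward}
Let $n\ge n_G$, $\varphi\in\Theta_{n+1}$ and $\partial\varphi=\sum\varphi_i\otimes s_i$. Then $\sum\nabla_{s_i}\varphi_i=0$ on $\cM'_n$. Consequently $\mathbf u_n$ is horizontal along the fibers of $\rho$.
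\end{Proposition}

\begin{proof}
Choose the basis $s_i$ so that it defines smooth curves, and take a nonzero conformal block on each. Its pull-back to $\cM_{n+1}$ has boundary value $\tau_i\otimes s_i$, where $\tau_i$ is its pull-back to $\cM_n$. Clearly $\nabla_{s_i}\tau_i=0$. It is enough to treat a general $E$, which is stable and has $\tau_i(E)\ne0$. Subtracting multiples of these sections, we may assume that all $\varphi_i(E)$ vanish.

Then $\varphi$ vanishes on $q^{-1}(Y_E)$. By Lemma~\ref{lem:local}, its differential there is pulled back from a section of $W'^\vee\otimes\cO_{\proj^2}(d)$ on $Y_E$. The direct image of $W'^\vee$ on $\proj^2$ is $W^\vee$. So $\sum d\varphi_i\otimes s_i$ lifts to a section of the middle term of
\[
  0\to\ad E\otimes K(d)\to W^\vee(d)\to H^1(\ad E\otimes K)\otimes\cO(d)\to0 .
\]
By Serre duality $W_x^\vee=H^1(\m_x\otimes\ad E\otimes K)$. Thus the extension class is the evaluation morphism $\RG(\ad E\otimes K)\otimes\cO\to\ad E\otimes K$, and the connecting homomorphism is multiplication. Hence $\sum s_i\,d\varphi_i=0$.

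The derivative of $\mathbf u_n$ factors through $N_{n+1}$. Its pairing with $\varphi$ is the expression which we have shown to vanish.
\end{proof}

\subsection{Extension of bundles from curves}

\begin{Lemma}\label{lem:extend}
Let $\Gamma\in\bP$, let $\Bbbk\supset\C$ be a field, and let $\cP$ be a bundle on $\Gamma_\Bbbk$ which is trivial over every residue field. Then $\cP$ extends to a bundle on $\proj^2_\Bbbk$ which is trivial on a line. Moreover $\Bun(\Gamma)$ is irreducible.
\end{Lemma}

\begin{proof}
By smoothness, $\cP$ is trivial over the total ring of fractions and over all completed local rings. The points of $G$ over an Artinian ring are products of root elements $x_\alpha(g)$. Hence $G$ satisfies weak approximation, and $\cP$ is trivial in a neighborhood of any finite set. (Compare \cite{BF}.)

Choose a curve $\Gamma_1$ meeting $\Gamma$ in a finite set, with $\cP$ trivial on $\Gamma\setminus\Gamma_1$. Choose a general line $\ell_0$ and a trivialization near $\Gamma\cap\Gamma_1$, and write the transition function as a product of root elements $x_\alpha(g)$. There is a curve $\Gamma_2$, missing $\Gamma_1\cap(\Gamma\cup\ell_0)$ and containing $\Gamma\cap\ell_0$, such that the second trivialization is defined on $\Gamma\setminus\Gamma_2$ and all $g$ are regular on $\Gamma\setminus(\Gamma_1\cup\Gamma_2)$.

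Extend each $g$ to a function on the affine surface $\proj^2\setminus(\Gamma_1\cup\Gamma_2)$ which vanishes on $\ell_0$. The same product defines a bundle outside the finite set $\Gamma_1\cap\Gamma_2$. It extends across this set \cite[Th.~6.13]{CS}.

For $\Bbbk=\C$ the hypothesis always holds by Steinberg's theorem. Scaling the functions $g$ connects $\cP$ to the trivial bundle. So the smooth stack $\Bun(\Gamma)$ is connected.
\end{proof}

\begin{Lemma}\label{lem:fibers}
Let $\Gamma\in\bP$.

\textup{(1)} Each bundle on $\Gamma$ lies in the image of $\cM'_n$ for all large $n$.

\textup{(2)} For large $n$, a general fiber of $\cM_n'\to\Bun(\Gamma)$ is connected.
\end{Lemma}

\begin{proof}
(1) Extend the bundle to $E\in\cM_m$ by Lemma~\ref{lem:extend}. Take general elementary transforms $\widehat E$ at $j$ points outside $\Gamma$. A section of $\ad\widehat E(K+\Gamma+C_i)$ is a section of $\ad E(d-3)$ whose $\g_{-2}$-component vanishes at every center except the $i$th. For large $j$ there is no such section, for any $i$. So restriction to $\Gamma\sqcup C_i$ is smooth at $\widehat E$. A general deformation of $\widehat E$ with the same restriction to $\Gamma$ is trivial on all $C_i$, and lies in $\cM'_{m+j}$.

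(2) Take a smooth chart $S\to\Bun(\Gamma)$ with $S$ and the nonempty fibers irreducible, and let $\Bbbk=\C(S)$. We claim that the generic bundle $\cP$ satisfies the hypothesis of Lemma~\ref{lem:extend} over a finitely generated regular extension of $\Bbbk$.

Let $\Gamma'$ be the normalization of a component of $\Gamma_{\mathrm{red}}$, and $p\in\Gamma'(\C)$. The map $S\to\Bun(\Gamma')$ is dominant. By the uniformization theorem, the trivializations of $\cP$ on $\Gamma'\setminus p$ form a torsor under the ind-group of maps $\Gamma'\setminus p\to G$, which is connected \cite[\S5]{LS}. This torsor is exhausted by the generic fibers of the maps from Schubert varieties in the affine Grassmannian to $\Bun(\Gamma')$. These fibers are geometrically normal, as Schubert varieties are normal.

In a large enough one, all Galois conjugates of a given geometric point lie in one connected component. This component is defined over $\Bbbk$ and is geometrically irreducible. We pass to its function field, for each $\Gamma'$. Only finitely many points of $\Gamma(\C)$ remain, and we pass to the function fields of the fibers of $\cP$ there. This proves the claim.

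We thus get a family $S'\to\cM_m$ extending $\cP$, where $S'\to S$ has geometrically irreducible generic fiber. Adding $j$ general elementary transforms as in (1) preserves this property. Consider the stack of bundles on blowups at $j$ points outside $\Gamma$ which are trivial on a line, have $c_2=m+j$, and satisfy $H^2(\ad\widehat E(-\Gamma))=0$. It is irreducible and smooth over $\Bun(\Gamma)$. Its fiber over $\Bbbk$ is smooth and connected, and receives a morphism from a geometrically irreducible variety. So this fiber is geometrically irreducible. The product of $\cM'_{m+j}$ and the space of centers is dense and open in this stack, and the assertion follows.
\end{proof}

\subsection{Descent}

By Lemma~\ref{lem:fibers}(1), the smooth morphisms $\cM'_n\times\bP\to\cB$ with $n>n_G$ cover $\cB$. We show that the pull-backs of $\mathbf u_n$ and $\mathbf u_{n'}$ to the fiber product agree. By Krull's intersection theorem, we may work over an infinitesimal neighborhood of one point $\Gamma\in\bP$.

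Take $m\ge n,n'$ as in Lemma~\ref{lem:fibers}(2). By Proposition~\ref{prop:ward}, $\mathbf u_m$ is the pull-back of a section $\tau$ over a dense open substack $O$ of the thickened $\Bun(\Gamma)$. This equality persists on the moduli stack of the blowup at a point $x\notin\Gamma$. Restricting it to $D^\circ$ and using \eqref{eq:un}, we see that $\mathbf u_{m-1}$ is also the pull-back of $\tau$ over $O$. By induction, so are $\mathbf u_n$ and $\mathbf u_{n'}$. The fiber product is smooth over the irreducible stack $\Bun(\Gamma)$, so the preimage of $O$ contains all associated points of the sheaf in question. Hence the two pull-backs agree.

We obtain $\mathbf u\in H^0(\cB,\lambda\otimes\V)$ with $\rho^*\mathbf u=\mathbf u_n$ for large $n$.

Let us check Theorem~\ref{thm:main}(1). A homomorphism $\V\to\cF$ which kills $\mathbf u$ kills the image of $N_n$ for large $n$, so it is zero. Conversely, a section $\sigma$ of $\lambda\otimes\cF$ gives linear maps $\sigma_n\colon N_n\to H^0(\cF(n))$. They form a homomorphism of modules by \eqref{eq:eigen}. The resulting map $\V\to\cF$ sends $\mathbf u$ to $\sigma$, because it does so on the covering.

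\subsection{End of the proof}

Put $J_n=H^0(\bP,\V(n))^*$, and let $\kappa_n\colon J_n\to\Theta_n$ be the map given by $\rho^*\mathbf u$. By \eqref{eq:eigen}, it intertwines $\partial_x$ with the transpose $x^*$ of multiplication by $x$. Since $N$ is finitely generated, $\kappa_n$ is bijective for large $n$ by Serre's theorem.

We argue by descending induction. Let $n\ge n_G$, and suppose that $\kappa_{n+1}$ and $\kappa_{n+2}$ are bijective. Then $\kappa_n$ is surjective by Proposition~\ref{prop:ext}(1).

Suppose $\kappa_n(\alpha)=0$. For a general $x\in\proj^2$, the hyperplane $x=0$ contains no associated point of $\V$. So $x^*\colon J_{n+1}\to J_n$ is surjective, and we write $\alpha=x^*\beta$. Then $\partial_x\kappa_{n+1}(\beta)=0$. Choose $y\ne x$. By Proposition~\ref{prop:ext}(2) and the induction hypothesis, there is $\gamma\in J_{n+2}$ with $y^*\gamma=\beta$ and $x^*\gamma=0$. Therefore
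\[
   \alpha=x^*y^*\gamma=y^*x^*\gamma=0 .
\]
This completes the proof of Theorem~\ref{thm:main}.

\end{document}
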